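\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dd}{\,{\rm d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Energy bands of helical structures]{Absolutely continuous energy bands for helical structures without translations}
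\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Thomas, the Schr\"odinger operator of a crystal has purely absolutely continuous spectrum. We prove the same for the infinite objective structures that have no translational symmetry, namely helices with an irrational twist angle. The potential is the unscreened Coulomb potential of any neutral charge distribution that is exponentially localized around the axis, plus any exponentially decaying term. There is no restriction on its size, on the energy, or on the arithmetic of the angle. We also show that the spectrum consists of non-degenerate bands and that every localized state of finite energy moves ballistically along the axis. The obstacle to Thomas' argument is a dense set of branch points in the complex quasimomentum. It is crossed by a quasianalytic continuation.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
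\tableofcontents

\section{Introduction}

The band theory of crystals rests on two facts. The Zak, or Bloch--Floquet, transform decomposes the Hamiltonian into fibers $H(t)$, and the eigenvalues of the fibers are not constant in the quasimomentum $t$. The second fact is due to Thomas \cite{Th}. It implies that the spectrum is absolutely continuous and that electrons move ballistically \cite{AK}. The survey \cite{Ku} describes its many extensions.

James' objective structures \cite{Ja} replace the lattice by a discrete group of isometries of $\R^3$. J\"ustel \cite{Ju} constructed the Zak transform for these groups, which gives the first fact, and asked how the theory of energy bands carries over \cite[Section 5.1]{Ju}. For helical groups, the decomposition is the basis of electronic structure calculations \cite{Ba}.

When the group contains translations, the second fact has been studied in some detail. Filonov and Klopp \cite{FK} proved absolute continuity for potentials that are periodic in some directions and decay superexponentially in the others. Filonov \cite{Fi} excluded eigenvalues under short range decay, and Hoang and Radosz \cite{HR} did so for line defects in planar crystals. Transport along periodic waveguides is treated in \cite{BDKMY}. Waveguides with a constant twist and their local perturbations are studied in \cite{EK,ES}. There the unperturbed system has a continuous screw symmetry, which again contains translations.

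This article treats the remaining infinite groups. They contain a screw motion by an irrational angle as a generator of a subgroup of finite index, and an invariant potential is only quasiperiodic along the axis. To our knowledge, it was not known whether such a potential can bind an electron, even if it is smooth and supported in a cylinder. We prove that the spectrum is purely absolutely continuous (Theorem \ref{thm:main}), that it consists of non-degenerate bands (Corollary \ref{cor:bands}), and that the asymptotic velocity along the axis never vanishes (Theorem \ref{thm:ballistic}). The class of potentials (Definition \ref{def:potential}) allows point nuclei and unscreened electrostatic interaction. The resulting potentials need not decay exponentially.

Thomas' method is to continue a flat band analytically to large $\Im t$, where the potential is negligible. At the energy $-\kappa^2$, the free resolvent is singular on the vertical half-lines $t=-\beta+i\tau$, $\tau\ge\kappa$, where $\beta$ runs through the axial frequencies of the structure. For a translation these frequencies are discrete, and one passes between the half-lines. For an irrational screw motion they are dense, and the half-lines are dense in a half-plane. At positive energies the fibers have a dense set of thresholds, and eigenvalues may be embedded among them.

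The proof has three steps. In Section \ref{sec:distortion} we deform the transverse momentum along a contour that moves with $t$. The contour always separates the frequencies above and below one fixed value. This restores analyticity around a single vertical line, on which Thomas' estimate holds. In Section \ref{sec:positive} the same deformation gives a holomorphic family on a wedge in $\C^2$, and a boundary uniqueness theorem shows that embedded bands have non-zero slope almost everywhere. Section \ref{sec:negative} deals with energies $-\kappa^2\le0$. Here the physical Fredholm determinant and the one attached to the vertical line live on sets that touch in only one point. We show that, for suitable $\eps\to0$, both are within $e^{-c/\eps}$ of one holomorphic function on the disc of radius $\eps$ around this point. That is just enough to transfer the vanishing of one determinant to the other.

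Several ingredients are classical. Complex distortion goes back to Aguilar and Combes \cite{AC}, and its momentum space form to Sigal \cite{Si}; see also \cite{Na}. A fixed deformation was combined with Thomas' estimate in \cite{FK}. The use of complex rotations is a variant of the argument of Combes and Thomas \cite{CT}, and the treatment of boundary values follows Agmon \cite{Ag}. Continuation through a dense set of weak singularities is the idea behind Borel's monogenic functions \cite{Bo}, and uniqueness through rapid holomorphic approximation is Beurling's form of quasianalyticity \cite[Chapter VII]{Ko}.

We do not know whether the theorem holds for arbitrary potentials with power decay, and we do not treat structures with a net charge. The statements and their consequences can be read from Sections \ref{sec:setting} and \ref{sec:applications} alone. Two standard estimates are proved in the appendix.

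\section{The Zak transform for helical structures}\label{sec:setting}

\subsection{Helical groups and channels}

Write the points of $\R^3$ as $X=(x,y)\in\R\times\R^2$, and let $O_\gamma$ be the rotation matrix with (possibly complex) angle $\gamma$. We fix the screw motion
$$g(x,y):=(x+1,O_\theta y),\qquad \theta/2\pi\notin\mathbb Q,$$
with fundamental domain $F:=[0,1)\times\R^2$.

This covers every infinite discrete group of isometries without non-trivial translations. Indeed, by Bieberbach's theorem \cite[Section 5.4]{Ra}, a free abelian subgroup of finite index acts as a lattice of translations on an invariant affine subspace. If this subspace had dimension two or three, the squares of the elements of the subgroup would be translations of $\R^3$. So it is a line, and the square of a generator has the form $g$ after a similarity transformation.

Let $\cH$ be the space of $g$-invariant functions with the norm of $L^2(F)$. The Zak transform
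$$\cZ f(t)(x,y):=\sum_{j\in\Z}e^{-it(x+j)}f(g^j(x,y))$$
is unitary from $L^2(\R^3)$ onto $L^2([0,2\pi),\frac{{\rm d}t}{2\pi};\cH)$. For a $g$-invariant potential $V$, it turns $H=-\Delta+V$ into the direct integral of the operators
$$H(t):=H_0(t)+V,\qquad H_0(t):=(D_x+t)^2-\Delta_y,\qquad D:=-i\partial.$$

Let $D_\vartheta$ be the angular momentum operator in the plane, and $L^2_m\subset L^2(\R^2)$ its eigenspace for $m\in\Z$. Every $v\in\cH$ has an orthogonal expansion into \emph{channels},
$$v=\sum_{\nu=(m,n)\in\Z^2}e^{i\beta_\nu x}v_\nu(y),\qquad \beta_\nu:=2\pi n-m\theta,\qquad v_\nu\in L^2_m .$$
The letter $m$ always denotes the first component of $\nu$. In the channel $\nu$,
$$H_0(t)-z=-\Delta_y-E_\nu,\qquad E_\nu=E_\nu(t,z):=z-(t+\beta_\nu)^2.$$
We call $t_0\in\R$ \emph{regular} if all the numbers $b_\nu:=t_0+\beta_\nu$ are non-zero. Only countably many points are not regular.

We use the Fourier transform $\widehat f(\xi)=\int e^{-i\xi\cdot y}f(y)\dd y$ in the transverse variable, and write $\eta^2:=\eta_1^2+\eta_2^2$ and $\la\eta\ra:=(1+|\eta|^2)^{1/2}$ for $\eta\in\C^2$.

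\subsection{Helical potentials}

\begin{definition}[Helical potential]\label{def:potential}
A helical potential is a sum $V=V_s+V_C$ of two real $g$-invariant functions such that, for some $\mu>0$ and $p>2$,
\begin{enumerate}
\item[(i)] $e^{\mu|y|}V_s\in L^p(F)$,
\item[(ii)] $V_C\in L^2(F)$ and $-\Delta V_C=4\pi Q$, where $Q$ is a $g$-invariant signed measure with $\int_Fe^{\mu|y|}\dd|Q|<\infty$ and $Q(F)=0$.
\end{enumerate}
\end{definition}

Decreasing $\mu$, we may and will assume $p<3$. The proof of Lemma \ref{lem:ewald} shows that every $Q$ as in (ii) has exactly one such potential $V_C$.

{\bf Example:} Take finitely many $g$-orbits of point nuclei with charges $Z_j$ at positions $X_j$, and an invariant electron density $0\le n_e\le Ce^{-c|y|}$ that makes the structure neutral. The Kohn--Sham potential with Dirac exchange is a helical potential, with $Q=n_e\dd X-\sum_jZ_j\delta_{X_j}$ and $V_s$ a multiple of $n_e^{1/3}$.

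The component of $V_C$ in the channel $\nu$ decays in general only at the rate $|\beta_\nu|$, which can be arbitrarily small. The next lemma is the substitute for exponential decay. For $c>0$, let
$$\cU_c:=\Big\{\eta\in\C^2\ \Big|\ |\Im\eta|\le\mu/2,\ \inf_{\beta\in\R}|\eta^2+\beta^2|\ge c\min(|\eta|,1)^4\Big\}.$$

\begin{lemma}[Ewald splitting]\label{lem:ewald}
A helical potential can be written as $V=V_1+V_2$ with real invariant terms, where $e^{\mu|y|}V_1\in L^p(F)$, the functions $\widehat V_{2,\nu}$ are holomorphic near $\cU_c$, and
\begin{equation}\label{ewald}
\sum_\nu\sup_{\eta\in\cU_c}\la\eta\ra^3|\partial^k\widehat V_{2,\nu}(\eta)|<\infty
\end{equation}
for every $c>0$ and every multi-index $k$.
\end{lemma}

\begin{proof}
Let $V_1-V_s$ be the convolution of $Q$ with ${\rm erfc}(|X|/2)/|X|$. This kernel is locally in $L^p$ and has Gaussian decay, so Minkowski's inequality gives the claim on $V_1$. Define $V_2$ by
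$$\widehat V_{2,\nu}(\eta):=4\pi e^{-\eta^2-\beta_\nu^2}\,\frac{\widehat Q_\nu(\eta)}{\eta^2+\beta_\nu^2}.$$
The functions $\widehat Q_\nu$ are holomorphic and uniformly bounded for $|\Im\eta|<\mu$, and $D_\vartheta\widehat Q_\nu=m\widehat Q_\nu$. Applying this identity twice and using Cauchy's estimates, we get $|\partial^k\widehat Q_\nu|\le C\la\eta\ra^2\la m\ra^{-2}$ on $\cU_c$. Together with the Gaussian factor, this proves \eqref{ewald} for the part $|\eta|\ge\mu/4$.

The identity also shows that $\widehat Q_\nu$ vanishes to order $|m|$ at the origin. For $\eta\in\cU_c$ with $|\eta|\le\mu/4$ and $|m|\ge5|k|+4$, the Schwarz lemma gives
$$|\partial^k\widehat V_{2,\nu}(\eta)|\le Ce^{-\beta_\nu^2}(2|\eta|/\mu)^{|m|-|k|}|\eta|^{-4(|k|+1)}\le Ce^{-\beta_\nu^2}2^{-|m|}.$$
For the finitely many remaining $m$ and $\nu\ne0$, the numbers $|\beta_\nu|$ are bounded below, because $\theta/2\pi$ is irrational. Then $|\eta^2+\beta_\nu^2|$ is bounded below on $\cU_c$. Finally, near the origin $\widehat Q_0$ is a holomorphic function of $\eta^2$ with $\widehat Q_0(0)=Q(F)=0$, so $\widehat V_{2,0}$ is holomorphic there. This proves \eqref{ewald}.

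Since $\R^2\subset\cU_1$, the function $V_2$ is bounded and decays faster than any power of $|y|$. Thus $V_1-V_s+V_2$ is a solution of Poisson's equation in $L^2(F)$. Such a solution is unique, as one sees by taking the Fourier transform in each channel.
\end{proof}

In particular $V\in L^1(F)\cap L^2(F)$. So $V$ is uniformly locally square integrable, and $H$ is self-adjoint on $H^2(\R^3)$. For real $t$, the kernel of $(H_0(t)+1)^{-1}$ is dominated by the sum of the Yukawa kernel over the group, whose $L^2(F)$-norm in one variable is bounded. Hence
\begin{equation}\label{HS}
V(H_0(t)+1)^{-1}\quad\text{and}\quad|V|^{1/2}(H_0(t)+1)^{-1}\quad\text{are Hilbert--Schmidt.}
\end{equation}
Therefore $H(t)$ is an analytic family with constant domain. Its essential spectrum for real $t$ is $[0,\infty)$, in which the thresholds $(t+\beta_\nu)^2$ are dense.

We can now state the main result.

\begin{theorem}[Absolute continuity for helical structures]\label{thm:main}
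Let $V$ be a helical potential.
\begin{enumerate}
\item[(i)] The spectrum of $H=-\Delta+V$ on $L^2(\R^3)$ is purely absolutely continuous.
\item[(ii)] There are countably many real $C^1$-functions $\lambda_j$ on open intervals, and Borel subsets $S_j$ of these intervals on which $\lambda_j'\ne0$, with the following property. For almost every $t$, the singular part of the spectral measure of $H(t)$ is carried by the countable set $\{\lambda_j(t)\,|\,j\text{ such that }t\in S_j\}$.
\end{enumerate}
\end{theorem}

The proof is completed in Section \ref{subsec:bands}.

\section{Distortion of the transverse momentum}\label{sec:distortion}

\subsection{Weighted spaces}

Put $\sigma:=1/p<1/2$ and $\Lambda:=\la D_x\ra^{1/2}\la D_y\ra^\sigma$. We write $\Lambda^{\pm1}\cH$ for the spaces with the norms $\|\Lambda^{\mp1}\cdot\|$. Let $\cX$ and its dual $\cX'$ be given by the norms
$$\|f\|_\cX^2:=\sum_\nu\la\beta_\nu\ra^{-1}\|\la y\ra^8f_\nu\|_{H^{-\sigma}}^2,\qquad
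\|u\|_{\cX'}^2:=\sum_\nu\la\beta_\nu\ra\|\la y\ra^{-8}u_\nu\|_{H^\sigma}^2 .$$

\begin{lemma}[Local singularities]\label{lem:sobolev}
Multiplication by an invariant function in $L^p(F)$ is bounded from $\Lambda^{-1}\cH$ to $\Lambda\cH$.
\end{lemma}

\begin{lemma}[The planar resolvent]\label{lem:planar}
For $\Im E\ne0$ let $G(E):=(-\Delta_y-E)^{-1}$, and let $G_m(E)$ be the restriction of $\la y\ra^{-8}G(E)\la y\ra^{-8}$ to $L^2_m$.
\begin{enumerate}
\item[(i)] Let $E$ range over a bounded set, which for $|m|\le2$ stays away from $0$. Then $G_m(E)$ is compact, and it is bounded together with its first two derivatives, uniformly in $m$ and $E$. Moreover $\|G_m(E)\|\to0$ as $|m|\to\infty$, uniformly in $E$.
\item[(ii)] For $|E|\ge1$, the norm of $\la y\ra^{-8}G(E)\la y\ra^{-8}:H^{-\sigma}\to H^\sigma$ is at most $C|E|^{\sigma-1/2}$.
\end{enumerate}
\end{lemma}

Both lemmas are proved in the appendix. By Lemmas \ref{lem:ewald} and \ref{lem:sobolev}, $\la y\ra^kV$ is bounded from $\cX'$ to $\cX$ for every $k$.

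We call a Fourier multiplier \emph{elliptic} if its symbol in the channel $\nu$ is bounded by $C(1+|\xi|^2+\beta_\nu^2)^{-1}$. An elliptic multiplier is compact from $\Lambda\cH$ to $\cX'$. Indeed, the part $|\xi|+|\beta_\nu|\ge r$ has norm $O(r^{2\sigma-1})$. The other part involves a bounded number of channels for each $m$, and $\la y\ra^{-8}1_{|D_y|\le r}$ is compact from $L^2(\R^2)$ to $H^\sigma$.

\subsection{Distorted operators}

\begin{definition}[Distortion]\label{def:distortion}
A distortion is a Lipschitz map $\Phi:\R^2\to\C^2$ that commutes with real rotations, is the identity outside a ball, and satisfies $|\Im\Phi|\le\mu/4$ and $\Phi(\xi)-\Phi(\xi')\in\cU_c$ for some $c>0$ and all $\xi,\xi'$.
\end{definition}

Let $J:=\det D\Phi$, a bounded radial function. We define $V^\Phi:=V_1^\Phi+V_2^\Phi$ as follows. On the Fourier side, $V_2^\Phi$ is the sum over $\nu$ of the operators that map each channel $\nu'$ to the channel $\nu+\nu'$ with the kernel
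\begin{equation}\label{kernel}
(2\pi)^{-2}\,\widehat V_{2,\nu}\big(\Phi(\xi)-\Phi(\xi')\big)J(\xi').
\end{equation}
With $\chi:=e^{-\mu\la y\ra/2}$, we put $V_1^\Phi:=A(\chi^{-2}V_1)A'$, where in each channel
\begin{equation}\label{AA}
\widehat{Af}(\xi):=\widehat{\chi f}(\Phi(\xi)),\qquad
A'u(y):=\frac{\chi(y)}{(2\pi)^2}\int e^{iy\cdot\Phi(\xi)}\widehat u(\xi)J(\xi)\dd\xi .
\end{equation}
Finally, $R^\Phi(t,z)$ is the multiplier with symbol $(\Phi(\xi)^2-E_\nu(t,z))^{-1}$. We omit $\Phi$ when it is the identity. If $\Phi$ is a bi-Lipschitz map of $\R^2$ onto itself, a change of variables gives
\begin{equation}\label{similar}
V^\Phi=UVU^{-1},\qquad R^\Phi=URU^{-1},\qquad\text{where }\widehat{Uf}=\widehat f\circ\Phi .
\end{equation}
The families used below are locally bounded, and their kernels and symbols depend holomorphically on the parameters. Hence they are holomorphic in norm.

Fix a regular point $t_0$ and write $t=t_0+s$ and $\omega:=z-s^2$. Then
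\begin{equation}\label{Enu}
E_\nu=\omega-b_\nu(2s+b_\nu).
\end{equation}
Let $\tau_0\ge0$ and $\lambda_0\in\R$ satisfy $\omega_0:=\lambda_0+\tau_0^2>0$. Choose $\rho_0$ with $\rho_0^2\ge8(\omega_0+1)$, and a real radial $\psi_0\in C_c^\infty(\R^2)$ that equals $1$ for $|\xi|\le2\rho_0$. For complex $h$ near $1$,
$$\Phi_h(\xi):=\xi+(h-1)\psi_0(\xi)\xi$$
is a distortion, because $\Phi_h(\xi)-\Phi_h(\xi')=\xi-\xi'+O(|h-1|\,|\xi-\xi'|)$. For real $h$ we write $U_h$ for the operator in \eqref{similar}. It is bounded and invertible on $\cX$, and strongly continuous in $h$.

\begin{lemma}[The moving contour]\label{lem:moving}
Assume that $E_\nu(t_0+i\tau_0,\lambda_0)\ne0$ for $|m|\le2$. For small $\delta,c_0>0$, consider the convex set
$$\cW:=\{(s,z)\,|\,|s-i\tau_0|<\delta,\ |z-\lambda_0|<\delta,\ |\Im z|<c_0\Im s\}.$$
Let $\omega_1$ be any real value of $\omega$ on $\overline\cW$, and put $h:=(\omega/\omega_1)^{1/2}$. Then
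$$T(s,z):=1+V^{\Phi_h}R^{\Phi_h}(t_0+s,z)$$
is a compact perturbation of the identity on $\cX$. It is holomorphic on $\cW$ and extends to a $C^1$-function on $\overline\cW$. Moreover:
\begin{enumerate}
\item[(i)] If $(s,z)\in\cW$ with $s$ imaginary and $z$ real, then $T(s,z)$ is similar to $1+VR(t_0+s,z)$.
\item[(ii)] If $\tau_0=0$ and $s,z$ are real, then $T(s,z)=U_h(1+VR^\sharp(s,z))U_h^{-1}$, where $R^\sharp$ acts as $G(E_\nu\mp i0)$ in the channels with $\pm b_\nu>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The weight $\la y\ra^8$ acts on the Fourier side as a differential operator. So \eqref{ewald} and Schur's test show that $V_2^{\Phi_h}:\cX'\to\cX$ is bounded. The operators \eqref{AA} differ from multiplication by $\chi$ by operators with Schwartz kernels, so $V_1^{\Phi_h}$ is bounded by Lemma \ref{lem:sobolev}. The bounds are uniform for $h$ near $1$, and $V^{\Phi_h}$ is holomorphic there.

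If $|\xi|\ge\rho_0$ or $|b_\nu|\ge\rho_0$, then \eqref{Enu} gives $\Re(\Phi_h^2-E_\nu)\ge c(1+|\xi|^2+b_\nu^2)$. Let $\chi_0$ be a smooth radial cutoff that equals $1$ for $|\xi|\le\rho_0$ and is supported in $|\xi|\le2\rho_0$. Then $R^{\Phi_h}$ is the sum of an elliptic multiplier, which is holomorphic near $\overline\cW$, and of
\begin{equation}\label{split}
\bigoplus_{|b_\nu|<\rho_0}h^{-2}\chi_0(D_y)\,G(E_\nu/h^2)\,\chi_0(D_y).
\end{equation}
By \eqref{Enu},
$$\Im\frac{E_\nu}{h^2}=-\frac{\omega_1b_\nu}{|\omega|^2}\big(2\Im s\,\Re\omega-(2\Re s+b_\nu)\Im\omega\big).$$
On $\cW$ we have $|\Im\omega|\le(c_0+2\delta)\Im s$. So the bracket is positive for all $|b_\nu|<\rho_0$ if $c_0$ and $\delta$ are small. Thus each $E_\nu/h^2$ stays in one open half-plane, which is determined by the sign of $b_\nu$.

By Lemma \ref{lem:planar}(i), the operator \eqref{split} is therefore compact and holomorphic on $\cW$, with bounded derivatives up to order two. As $\cW$ is convex, it extends to a $C^1$-function on the closure. In the situations (i) and (ii) the number $h$ is real, and the claims follow from \eqref{similar}.
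\end{proof}

\subsection{Thomas' estimate on a vertical line}

\begin{proposition}[Invertibility on a vertical line]\label{prop:line}
Let $t_0$ be regular and $\lambda\in\R$, and put $\kappa:=\sqrt{\max(-\lambda,0)}$. Then $1+VR(t_0+i\tau,\lambda)$ is invertible on $\cX$ for all $\tau$ outside a discrete subset of $(\kappa,\infty)$.
\end{proposition}

\begin{proof}
Here $E_\nu=\lambda+\tau^2-b_\nu^2-2i\tau b_\nu$ is not real, so Lemma \ref{lem:moving} applies at every $\tau_0>\kappa$. By the analytic Fredholm theorem, the set of exceptional $\tau$ either contains a neighborhood of $\tau_0$ or does not accumulate at $\tau_0$. Since $(\kappa,\infty)$ is connected, it suffices to find one $\tau$ that is not exceptional.

Let $\tau$ be large. If $|b_\nu|\ge1$, then $\big||\xi|^2-E_\nu\big|\ge c|b_\nu|(\tau+|\xi|)$. This follows from the imaginary part for $|\xi|\le2\tau$ and from the real part otherwise. If $|b_\nu|<1$, we apply Lemma \ref{lem:planar}(ii). Together these give $\|R(t_0+i\tau,\lambda)\|_{\cX\to\cX'}\le C\tau^{2\sigma-1}$, which tends to zero.
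\end{proof}

\section{Energy bands at positive energies}\label{sec:positive}

\subsection{A uniqueness lemma on a wedge}

A $C^1$-function that is nowhere locally constant can still have zero derivative on a set of positive measure. A band of this kind would produce singular spectrum. The following lemma is used to exclude it.

\begin{lemma}[Bands of zero slope]\label{lem:wedge}
Let $\cW$ be as in Lemma \ref{lem:moving} with $\tau_0=0$, and let $(s_1,z_1)$ be real with $|s_1|,|z_1-\lambda_0|<\delta$. Near this point, let $\Psi$ be holomorphic on $\cW$ and $C^1$ on $\overline\cW$, with $\Psi(s_1,z_1)=0$ and $\partial_z\Psi(s_1,z_1)\ne0$. Then the real zeros of $\Psi$ near $(s_1,z_1)$ lie on a $C^1$-graph $z=\lambda(s)$. If $\Psi(s,\lambda(s))=0$ and $\lambda'(s)=0$ on a set $S$ of positive measure, then $\lambda$ is constant on a subset of $S$ of positive measure.
\end{lemma}

\begin{proof}
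Normalize $\partial_z\Psi(s_1,z_1)=1$. The first claim is the implicit function theorem for $\Re\Psi$. Differentiating along $S$ gives $\partial_s\Psi(s,\lambda(s))=0$ at all non-isolated points of $S$. We replace $S$ by a compact set of such points with positive measure and small diameter. After a new normalization we may then assume
$$|\partial_z\Psi-1|\le1/4,\qquad|\partial_s\Psi|\le c_0/8$$
on the intersection of $\overline\cW$ with a ball that contains all points used below.

Let $I:=(\min S,\max S)$ and $\Omega_S:=\{s\,|\,\Re s\in I,\ \operatorname{dist}(\Re s,S)<\Im s<|I|\}$. This is a Jordan domain whose boundary is rectifiable and contains $S$. For $s\in\Omega_S$, choose $s'\in S$ with $|s-s'|\le2\Im s$. Then $|\Psi(s,\lambda(s'))|\le\frac{c_0}4\Im s$. Hence $z\mapsto z-\Psi(s,z)$ is a contraction of the disc $|z-\lambda(s')|\le\frac{c_0}2\Im s$ into itself, and $\Psi(s,\cdot)$ has a zero $z(s)$ in this disc. It does not depend on $s'$, because $\Psi(s,\cdot)$ is injective on the convex slice. So $z(s)$ is holomorphic on $\Omega_S$.

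As $s\to s'\in S$ we have $z(s)\to\lambda(s')$. The derivative $z'=-\partial_s\Psi/\partial_z\Psi$ is therefore bounded and tends to $0$ at every point of $S$. A bounded holomorphic function on a rectifiable Jordan domain vanishes if its boundary values vanish on a set of positive length \cite[Chapter 10]{Du}. Thus $z$ is constant, and so is $\lambda$ on $S$.
\end{proof}

\subsection{Embedded bands}

Let $\cT\subset\R^2$ be the locally finite union of the parabolas $\lambda=(t+\beta_\nu)^2$ with $|m|\le2$. By the splitting \eqref{split} with $h=1$, the operator $R(t,z):\cX\to\cX'$, for real $t$ and $\Im z>0$, has continuous boundary values $R^+(t,\lambda)$ off $\cT$. Define
$$\cE:=\{(t,\lambda)\notin\cT\,|\,\lambda>0,\ 1+VR^+(t,\lambda)\text{ is not invertible}\}.$$
If $\lambda>0$ and $(t,\lambda)\notin\cT\cup\cE$, then $(H(t)-z)^{-1}=R(1+VR)^{-1}$ stays bounded from $\cX$ to $\cX'$ for $z$ near $\lambda$ with $\Im z>0$. So the spectrum of $H(t)$ is absolutely continuous near $\lambda$.

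\begin{proposition}[Embedded bands have non-zero slope]\label{prop:positive}
The points $(t,\lambda)\in\cE$ with regular $t$ are covered by countably many sets $\{(t,\lambda_j(t))\,|\,t\in S_j\}$, where $\lambda_j$ is $C^1$, $S_j$ is a Borel set, and $\lambda_j'\ne0$ almost everywhere on $S_j$.
\end{proposition}

\begin{proof}
Let $(t_0,\lambda_0)$ be such a point, and apply Lemma \ref{lem:moving} with $\tau_0=0$. Let $\cE_d$ be the Borel set of real $(s,z)$ near $(0,\lambda_0)$ with $(t_0+s,z)\in\cE$ and $\dim\ker(1+VR^\sharp(s,z))=d$. By Lindel\"of's theorem, it suffices to describe each $\cE_d$ near each of its points $(s_1,z_1)$. We choose $\omega_1=z_1-s_1^2$, so that $h=1$ at this point.

{\it Step 1: a transversal derivative.} At $(s_1,z_1)$, take $f\ne0$ with $f=-Vu$ and $u=R^+f$. Then $\la R^+f,f\ra=-\la u,Vu\ra$ is real. The form $\Im R^+$ is non-negative, so it annihilates $f$. This means that
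\begin{equation}\label{nojump}
G(E_\nu+i0)f_\nu=G(E_\nu-i0)f_\nu\qquad\text{for all }\nu.
\end{equation}
Hence $R^\sharp f=(R^\sharp)^*f=u$. It follows that $Tf=0$, and that for every $f'\in\cX$
$$\la Tf',u\ra=\la f',u\ra-\la R^\sharp f',f\ra=0 .$$

Since $\la y\ra^kf\in\cX$ for every $k$, the vector $U_h^{-1}f$ is differentiable in the real parameter $h$. By Lemma \ref{lem:planar}(i), $R^\sharp$ is differentiable in $z$. We differentiate the formula in Lemma \ref{lem:moving}(ii). The factors $U_h^{\pm1}$ do not contribute, because $Tf=0$ and $u$ annihilates the range of $T$. Thus
$$\la\partial_zT\,f,u\ra=-\la\partial_zR^\sharp f,f\ra .$$
By \eqref{nojump}, $\la G(E_\nu\pm i0)f_\nu,f_\nu\ra$ is real. For either sign, the real part of its derivative with respect to the energy is therefore
$$\lim_{\eps\downarrow0}\frac{\Im\la G(E_\nu+i\eps)f_\nu,f_\nu\ra}{\eps}=\frac1{(2\pi)^2}\int\frac{|\widehat f_\nu(\xi)|^2}{(|\xi|^2-E_\nu)^2}\dd\xi .$$
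This is positive unless $f_\nu=0$. Consequently $\la\partial_zT\,f,u\ra\ne0$.

{\it Step 2: reduction to a scalar function.} Write $T(s,z)$ in blocks, splitting the domain into $\ker T(s_1,z_1)$ and a complement, and the target into a complement of the range of $T(s_1,z_1)$ and this range. Near $(s_1,z_1)$ the block $T_{22}$ is invertible. The $d\times d$ matrix $M:=T_{11}-T_{12}T_{22}^{-1}T_{21}$ is holomorphic on $\cW$ and $C^1$ on $\overline\cW$, and $\dim\ker M=\dim\ker T$. So $M=0$ on $\cE_d$. The function $\Psi:=\la Mf,u\ra$ thus vanishes on $\cE_d$, and $\partial_z\Psi=\la\partial_zT\,f,u\ra\ne0$ at $(s_1,z_1)$. By Lemma \ref{lem:wedge}, $\cE_d$ is locally of the form $\{(s,\lambda(s))\,|\,s\in S\}$ with $\lambda\in C^1$.

{\it Step 3: the slope.} Suppose that $\lambda'=0$ on a subset of $S$ of positive measure. By Lemma \ref{lem:wedge}, $\lambda$ equals a constant $\lambda_*$ on such a subset. The boundary values of $\det M(\cdot,\lambda_*)$ then vanish on a set of positive measure, so this function vanishes identically. By the analytic Fredholm theorem, $T(s,\lambda_*)$ is not invertible anywhere in the half-disc $|s|<\delta$, $\Im s>0$. For imaginary $s$, this contradicts Lemma \ref{lem:moving}(i) and Proposition \ref{prop:line}.
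\end{proof}

\section{Energy bands at non-positive energies}\label{sec:negative}

The aim of this section is the following result.

\begin{theorem}[Absence of flat bands]\label{thm:flat}
Let $\lambda=-\kappa^2$ with $\kappa\ge0$. The set of real $t$ for which $\lambda$ is an eigenvalue of $H(t)$ has measure zero.
\end{theorem}

{\it For the rest of this section, assume that this set has positive measure.} If $\kappa>0$, then $V(H_0(t)-\lambda)^{-1}$ is compact and holomorphic for $|\Im t|<\kappa$. By the analytic Fredholm theorem, $\lambda$ is then an eigenvalue of $H(t)$ throughout this strip.

\subsection{The base point and the contours}

Given $t_0$ and $\eps>0$, call a channel \emph{resonant} if $|b_\nu|<20\eps$. Let $N(\eps)$ be the smallest $|m|$ of a resonant channel.

\begin{lemma}[Choice of the base point]\label{lem:base}
For almost every $t_0$ there is $c>0$ such that
\begin{equation}\label{base}
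|b_\nu|\ge c\la m\ra^{-2}\ \text{ for all }\nu,\qquad\text{and}\qquad\limsup_{\eps\to0}\eps N(\eps)>0 .
\end{equation}
\end{lemma}

\begin{proof}
For each $m$, the set of $t_0\in[0,2\pi)$ with $\min_n|b_{(m,n)}|<r$ has measure at most $2r$. So the first condition fails for a given $c$ on a set of measure $O(c)$. Likewise, $\eps N(\eps)<c$ holds on a set of measure at most $80c+40\eps$. By Fatou's lemma, the upper limit is less than $c$ on a set of measure at most $80c$. Now let $c\to0$.
\end{proof}

Fix such a $t_0$. It is regular, and $N(\eps)\to\infty$ as $\eps\to0$. If $\kappa=0$, we also choose it to be a density point of the set in Theorem \ref{thm:flat}. We write
$$t=t_0+i\kappa+w,\qquad z=\lambda .$$
For $\kappa=0$, let $Z$ be the set of real $w$ for which $\lambda$ is an eigenvalue of $H(t)$. For $\kappa>0$, let $Z:=-i(0,\kappa)$. In both cases $\lambda$ is an eigenvalue for all $w\in Z$. For small $\eps$, the set $Z$ meets a diameter of the disc $|w|<\eps/2$ in length at least $\eps/4$.

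We need to reach almost all of a half-disc $\Im w>0$. This requires distortions by large angles, which for $\kappa=0$ approach $\pi/2$. Let $\alpha\in(0,1)$ and $\rho_1>0$ be small, with $\rho_2:=e^{1/\alpha}\rho_1\le1$. For $\rho=|\xi|$, put
$$\varphi(\rho):=\min(\rho/\rho_1,1)^\alpha,\qquad\psi(\rho):=\min(1,\alpha\log_+(\rho_2/\rho)),\qquad a(\rho):=\sqrt{\kappa^2+\rho^2}-\kappa .$$
Note that $\varphi(\rho)\ge\min(\rho,1)$. For $\zeta$ in the half-annulus $\cA:=\{\Re\zeta>0,\ 1/4<|\zeta|<4\}$ and complex $|\gamma|\le1$, define
$$h:=(1-\varphi)\zeta+\varphi,\qquad\Gamma_\zeta:=ah,\qquad k:=\Big(h\,\frac{2\kappa+ah}{2\kappa+a}\Big)^{1/2},\qquad\Phi_{\zeta,\gamma}(\xi):=k(\rho)O_{\gamma\psi(\rho)}\xi,$$
with the principal root. Then $\Phi_{\zeta,\gamma}$ is the identity for $\rho\ge\rho_2$, and $\Phi_{1,0}$ is the identity everywhere. Since $\rho^2=a(2\kappa+a)$, the symbol factorizes:
\begin{equation}\label{factor}
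\Phi_{\zeta,\gamma}(\xi)^2-E_\nu=\big(\Gamma_\zeta(\rho)+i(w+b_\nu)\big)\big(2\kappa+\Gamma_\zeta(\rho)-i(w+b_\nu)\big).
\end{equation}

\begin{lemma}[Large distortions]\label{lem:large}
There are absolute constants $\alpha,c>0$ such that the following holds for all small $\rho_1$.
\begin{enumerate}
\item[(i)] $\Phi_{\zeta,\gamma}$ is a distortion with constant $c$ and Lipschitz constant at most $1/c$. For real $\zeta,\gamma$, it is a bi-Lipschitz map of $\R^2$ onto itself that preserves the balls of radius $\rho_1$ and $\rho_2$.
\item[(ii)] $\Re\Gamma_\zeta$ is strictly increasing, and
$$|\Gamma_\zeta(\rho)-\Gamma_\zeta(\ell)+ib|\ge c\,\varphi(\rho)|b|\qquad\text{for }\rho,\ell>0,\ b\in\R.$$
\end{enumerate}
\end{lemma}

\begin{proof}
All constants in this proof are absolute. We have $1/5\le|h|\le4$, $\Re h\ge\varphi$ and $|\rho h'|\le5\alpha\varphi$. If $\kappa=0$, then $k=h$. If $\kappa>0$, then $k^2/h-1$ vanishes for $\rho\ge\rho_1$. For $\rho\le\rho_1$, this function and its derivative with respect to $\log\rho$ are bounded by a $\kappa$-dependent multiple of $\rho^2\le\rho_1^2\varphi$. So in both cases, for small $\rho_1$,
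$$c\le|k|\le C,\qquad\Re k\ge c\varphi,\qquad\big|\rho\,(kO_{\gamma\psi})'\big|\le C\alpha\varphi .$$
Here we used that $\varphi=1$ wherever $\psi'\ne0$.

Let $\rho'=|\xi'|\le|\xi|=\rho$, and put $d:=|\xi-\xi'|$. Since $\rho'\log(\rho/\rho')\le d$,
$$\eta:=\Phi_{\zeta,\gamma}(\xi)-\Phi_{\zeta,\gamma}(\xi')=k(\rho)O_{\gamma\psi(\rho)}(\xi-\xi')+O(\alpha\varphi(\rho)d).$$
Thus $|\eta|\le Cd$ and $\eta^2=(\tilde kd)^2$ with $\tilde k=k(\rho)+O(\alpha\varphi(\rho))$. For small $\alpha$ and real $\beta$ we obtain
$$|\eta^2+\beta^2|=|\tilde kd+i\beta|\,|\tilde kd-i\beta|\ge c\,\varphi(\rho)^2d^2\ge c\min(|\eta|,1)^4 .$$
Also $|\Im\Phi_{\zeta,\gamma}|\le C\rho_2\le\mu/4$ for small $\rho_1$. For real $\zeta$, the function $\rho k(\rho)$ has derivative at least $c$ and equals $\rho$ for $\rho\ge\rho_1$. This proves (i).

Since $a(\rho)/\rho$ is non-decreasing, $a(\rho')\log(\rho/\rho')\le a(\rho)-a(\rho')$. As before,
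$$\Gamma_\zeta(\rho)-\Gamma_\zeta(\rho')=\big(h(\rho)+O(\alpha\varphi(\rho))\big)\big(a(\rho)-a(\rho')\big).$$
So $\Re\Gamma_\zeta$ is strictly increasing. Moreover, $\Xi:=\Gamma_\zeta(\rho)-\Gamma_\zeta(\ell)$ satisfies $|\Re\Xi|\ge c\varphi(\rho)|\Xi|$, whichever of $\rho$ and $\ell$ is larger. Now (ii) follows from $|\Xi+ib|\ge\max(|\Re\Xi|,|b|-|\Xi|)$.
\end{proof}

\subsection{Elimination of the small momenta}

We split all functions into an inner part $|\xi|\le\rho_2$ and an outer part $|\xi|>\rho_2$, marked by the indices $\rm i$ and $\rm o$. Let $Y$ be the multiplier with symbol $(\rho/|m|)^4$ on the inner part of the channels with $|m|\ge4$, and with symbol $1$ otherwise. Let $\cY$ and $\cY'$ have the norms $\|Y^{-1}\Lambda^{-1}f\|$ and $\|Y\Lambda u\|$. We regard $V^\Phi$ as a block operator from $\cY'$ to $\cY$. The block $V_{\rm oo}$ does not depend on $\Phi=\Phi_{\zeta,\gamma}$.

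\begin{lemma}[The inner blocks of the potential]\label{lem:blocks}
The blocks $V^\Phi_{\rm ii}$, $V^\Phi_{\rm io}$ and $V^\Phi_{\rm oi}$ have norm at most $C\rho_2$, where $C$ is independent of $\rho_1$, $\zeta$ and $\gamma$.
\end{lemma}

\begin{proof}
Let $L:=\prod_{|j|\le3}(D_\vartheta-j)$. For a function $f$ on the inner ball,
\begin{equation}\label{hardy}
\|Y^{-1}f\|_{L^2}\le C\big(\|f\|_{L^2}+\|\rho^{-4}Lf\|_{L^2}\big).
\end{equation}
The operator $L$ has order seven, and the coefficients of its derivatives of order $j$ are homogeneous polynomials of degree $j$. It annihilates all polynomials of degree at most three, so only the orders $j\ge4$ occur. As $\Phi$ commutes with rotations, $L(f\circ\Phi)=(Lf)\circ\Phi$ for holomorphic $f$. Hence, on the inner ball, $\rho^{-4}L(f\circ\Phi)$ is bounded by a constant times the derivatives of $f$ of order at most seven at $\Phi(\xi)$. No radial derivative of $\Phi$ occurs.

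Apply this to the kernel \eqref{kernel}, in each variable that lies in the inner ball. By \eqref{ewald}, the resulting kernels are bounded by $C_\nu\la\xi-\xi'\ra^{-3}$ with $\sum_\nu C_\nu<\infty$. Their Hilbert--Schmidt norms are $O(C_\nu\rho_2)$, which proves the claim for $V_2$.

For $V_1$, note that $\eta\mapsto\chi(y)e^{-iy\cdot\eta}$ is holomorphic for $|\Im\eta|<\mu/2$ with values in $H^1(\R^2)$. The same argument shows that the inner parts of $A:\Lambda\cH\to\cY$ and $A':\cY'\to\Lambda^{-1}\cH$ have norm $O(\rho_2)$. The outer parts are uniformly bounded, and Lemma \ref{lem:sobolev} completes the proof.
\end{proof}

Let $R_{\rm i}(w,\zeta)$ be the inner part of $R^\Phi$. By \eqref{factor}, it does not depend on $\gamma$. Let $P_\eps$ be the projection onto the momenta $|\xi|\le\rho_1$ of the resonant channels. We define $R_{\rm i}^\eps(w,\zeta)$ by setting the symbol of $R_{\rm i}(w,\zeta)$ equal to zero on the range of $P_\eps$.

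For $\Im w>0$, let $\ell_w$ be given by $a(\ell_w)=2|w|$, and put
$$\cA_w:=\{\zeta\in\cA\,|\,\Re\Gamma_\zeta(\ell_w)>\Im w\}.$$
For small $w$, this is the intersection of $\cA$ with a half-plane $\Re\zeta>x_0$, where $x_0\le1/2$. So it is connected and contains $1$.

\begin{lemma}[The inner resolvent]\label{lem:inner}
There is a constant $C$, independent of the small parameter $\rho_1$, such that the following holds when $\eps$ is small (depending on $\rho_1$) and $|w|<\eps$. The symbol of $Y\Lambda^2R_{\rm i}(w,\zeta)$ is bounded by $C$ if
\begin{enumerate}
\item[(a)] $\zeta=1$ and $w\in Z\cup\{0\}$, or
\item[(b)] $\Im w>0$ and $\Gamma_\zeta(\ell)=-iw$ for some $\ell>0$.
\end{enumerate}
The symbol of $Y\Lambda^2R_{\rm i}^\eps(w,\zeta)$ is bounded by $C$ if
\begin{enumerate}
\item[(c)] $\zeta=1$, or
\item[(d)] $\Im w>0$ and $\zeta\in\cA_w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $q$ for the modulus of \eqref{factor}. For $|m|\le3$, the numbers $|b_\nu|$ are bounded below, so both factors have modulus at least $|b_\nu|/2$. For $|m|\ge4$, we need $q\ge c\rho^4|m|^{-4}\la b_\nu\ra$.

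In case (a), the real part of the undistorted symbol gives $q\ge\rho^2+(\Re w+b_\nu)^2$.

In case (b), the first factor has modulus at least $c\rho|b_\nu|$ by Lemma \ref{lem:large}(ii). The second has real part at least $a\varphi\ge c\rho^3$. So $q\ge c\rho^4|b_\nu|$, which suffices by \eqref{base}.

In cases (c) and (d), the resonant channels occur only with $\rho\ge\rho_1$, where $q\ge\rho^2/2$ for small $\eps$. For the other channels we have $q\ge b_\nu^2/4$ in case (c), which again suffices by \eqref{base}. In case (d), choose $\ell<\ell_w$ with $\Re\Gamma_\zeta(\ell)=\Im w$. The first factor equals $\Gamma_\zeta(\rho)-\Gamma_\zeta(\ell)+ib'$ with real $b'$, and
$$|b'-b_\nu|=|\Gamma_\zeta(\ell)+iw|\le9|w|\le|b_\nu|/2 .$$
We conclude as in case (b).
\end{proof}

We now fix $\rho_1$ so small that the product of the bounds in Lemmas \ref{lem:blocks} and \ref{lem:inner} is at most $1/2$. From here on, constants may depend on $\rho_1$. The outer part $R_{\rm o}(w)$ is an elliptic multiplier that is holomorphic near $w=0$. In cases (a) and (b), define on $\cY_{\rm o}$
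\begin{equation}\label{K}
K(w,\zeta):=\Big(V_{\rm oo}-V^\Phi_{\rm oi}R_{\rm i}(1+V^\Phi_{\rm ii}R_{\rm i})^{-1}V^\Phi_{\rm io}\Big)R_{\rm o},\qquad\Phi=\Phi_{\zeta,0}.
\end{equation}
Then $1+K$ is the Schur complement of the invertible inner block of $1+V^\Phi R^\Phi$. So one of these operators has a kernel exactly when the other does. In cases (c) and (d), define $K^\eps(w,\zeta)$ by the same formula with $R_{\rm i}^\eps$.

For real $\zeta$, the operator $U$ in \eqref{similar} is bounded and invertible on $\cY$ and $\cY'$. It commutes with $P_\eps$ and is the identity on the outer part. Hence
\begin{equation}\label{realzeta}
K(w,\zeta)=K(w,1),\qquad K^\eps(w,\zeta)=K^\eps(w,1)\qquad\text{for real }\zeta,
\end{equation}
whenever the left-hand sides are defined. By the identity theorem, the second formula holds for all $\zeta\in\cA_w$.

The next lemma is the main estimate.

\begin{lemma}[Resonant channels are exponentially weak]\label{lem:weak}
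Let $|w|<\eps$, and assume either (a), or both (b) and (d). Then
$$\|K(w,\zeta)-K^\eps(w,1)\|\le Ce^{-N(\eps)}.$$
Moreover, $K_*:=K(0,1)$ is compact, and $\sup_{|w|<\eps}\|K^\eps(w,1)-K_*\|\to0$ as $\eps\to0$.
\end{lemma}

\begin{proof}
Consider
$$B_\gamma:=(1+V^\Phi_{\rm ii}R_{\rm i})^{-1}V^\Phi_{\rm io},\qquad\Phi=\Phi_{\zeta,\gamma}.$$
This operator is bounded and holomorphic for $|\gamma|<1$. For real $\gamma$ we have $\Phi_{\zeta,\gamma}=\Phi_{\zeta,0}\circ\Phi_{1,\gamma}$. Composition with $\Phi_{1,\gamma}$ multiplies the channel $\nu$ by $e^{im\gamma\psi(\rho)}$, and commutes with $R_{\rm i}$. Since $\psi=1$ for $\rho\le\rho_1$, a change of variables in \eqref{kernel} and \eqref{AA} gives
$$\widehat{(B_0u)_\nu}(\xi)=e^{-im\gamma}\,\widehat{(B_\gamma u)_\nu}(\xi),\qquad|\xi|\le\rho_1 .$$
This identity persists for complex $\gamma$. Let $\gamma\to-i$ for the channels with $m>0$, and $\gamma\to i$ for those with $m<0$. As resonant channels have $|m|\ge N(\eps)$, we obtain $\|P_\eps B_0\|\le Ce^{-N(\eps)}$. The resolvent identity, with $\Phi=\Phi_{\zeta,0}$, gives
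$$K^\eps(w,\zeta)-K(w,\zeta)=V^\Phi_{\rm oi}(1+R_{\rm i}^\eps V^\Phi_{\rm ii})^{-1}R_{\rm i}P_\eps B_0R_{\rm o}.$$
Since $K^\eps(w,\zeta)=K^\eps(w,1)$, the first claim follows.

By \eqref{hardy} and the form of $L$, the space $\cX$ is continuously embedded in $\cY$. As $R_{\rm o}$ is elliptic, $VR_{\rm o}:\cY_{\rm o}\to\cY$ is compact, and so is $K_*$.

Finally, compare $R_{\rm i}^\eps(w,1)$ with $R_{\rm i}(0,1)$ as operators from $\cY$ to $\cY'$. This multiplies their symbols by that of $Y^2\Lambda^2$. In a non-resonant channel the symbols differ by at most $C\eps\la b_\nu\ra b_\nu^{-4}$, which contributes $O(\eps)$ by \eqref{base}. In a resonant channel both are $O(\rho^{-2})$, which contributes $O(N(\eps)^{-8})$. This proves the last claim.
\end{proof}

\subsection{Crossing the branch points}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
{\it Step 1: the determinant above the branch points.} For small $\delta$, let
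$$\Omega:=\{w\,|\,|w|<\delta,\ \Im w>|w|^{1+\alpha/4}\},\qquad\Omega_\ell:=\{w\in\Omega\,|\,1/2<|w|/a(\ell)<2\}.$$
The equation $\Gamma_\zeta(\ell)=-iw$ has the solution
$$\zeta(w,\ell):=\frac{-iw/a(\ell)-\varphi(\ell)}{1-\varphi(\ell)} .$$
On $\Omega_\ell$ we have $\varphi(\ell)\le C|w|^{\alpha/2}$ and $\Im w/a(\ell)\ge|w|^{\alpha/4}/2$. So $\zeta(w,\ell)\in\cA$ if $\delta$ is small. By Lemma \ref{lem:inner}(b), $K(w,\zeta(w,\ell))$ is holomorphic on $\Omega_\ell$. For imaginary $w$, the number $\zeta(w,\ell)$ is real, and the operator equals $K(w,1)$ by \eqref{realzeta}. Every non-empty intersection $\Omega_\ell\cap\Omega_{\ell'}$ is connected and meets the imaginary axis. So these families define one holomorphic family $K_+$ on $\Omega$.

If we choose $a(\ell)=|w|$, then $\zeta(w,\ell)\in\cA_w$, because $\Re\Gamma_\zeta$ is strictly increasing. Lemma \ref{lem:weak} gives
\begin{equation}\label{close}
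\|K_+(w)-K^\eps(w,1)\|\le Ce^{-N(\eps)},\qquad w\in\Omega,\ |w|<\eps .
\end{equation}
In particular $K_+(w)\to K_*$ as $w\to0$.

Choose an operator $K_{\rm f}$ of finite rank with $\|K_*-K_{\rm f}\|<1/4$. On the set $\|K-K_{\rm f}\|\le1/2$, the function
$$\mathcal D(K):=\det\big(1+K_{\rm f}(1+K-K_{\rm f})^{-1}\big)$$
is holomorphic, bounded and Lipschitz. It vanishes exactly when $1+K$ has a kernel. For small $\delta$ and $\eps$, we obtain uniformly bounded holomorphic functions
$$d_+(w):=\mathcal D(K_+(w))\ \text{ on }\Omega,\qquad d_\eps(w):=\mathcal D(K^\eps(w,1))\ \text{ on }\{|w|<\eps\}.$$

{\it Step 2: transfer of smallness.} Let $w\in Z$ with $|w|<\eps$, and let $u$ be an eigenfunction of $H(t)$ for $\lambda$. Then $f:=-Vu\in\cY$ satisfies $u=Rf$, so it is a non-zero element of $\ker(1+VR)$. Thus $\mathcal D(K(w,1))=0$. By Lemma \ref{lem:weak}, $|d_\eps|\le Ce^{-N(\eps)}$ on $Z$.

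We use the two-constants theorem in the following form. Let a holomorphic function be bounded by $1$ on the unit disc, and by $r<1$ on a subset of $[-1/2,1/2]$ of length at least $1/4$. Then it is bounded by $r^c$ on the disc of radius $1/2$, with an absolute $c>0$. (Compare the logarithm of its modulus with the Green potential of length measure on the subset.) Together with \eqref{close}, this gives
$$|d_+(w)|\le Ce^{-cN(\eps)},\qquad w\in\Omega,\ |w|<\eps/2 .$$
By \eqref{base}, there is a sequence $\eps_j$ with $\eps_{j+1}\le\eps_j/2$ along which the right-hand side is at most $Ce^{-c/\eps_j}$.

{\it Step 3: quasianalyticity.} Put $w(v):=v-i(-iv)^{1+\alpha/8}$ for $\Im v>0$. With $\phi=\arg(-iv)\in(-\pi/2,\pi/2)$,
$$\Im w(v)=|v|\cos\phi-|v|^{1+\alpha/8}\cos\big((1+\alpha/8)\phi\big)\ge c|v|^{1+\alpha/8}$$
for small $v$, since the second cosine is negative near $\phi=\pm\pi/2$. So $w(v)$ maps a small half-disc into $\Omega$, and $w(v)/v\to1$ as $v\to0$.

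The function $d_+(w(v))$ is bounded and holomorphic on this half-disc. Its boundary values are at most $Ce^{-c/\eps_j}$ in modulus on the disjoint intervals $\eps_j/8<v<\eps_j/4$. For large $j$, each interval contributes at most $-c/16$ to the integral of the logarithm of the modulus. For a non-zero bounded holomorphic function this integral is finite \cite[Theorem 2.2]{Du}. Hence $d_+\equiv0$.

{\it Step 4: the contradiction.} For every small $w\in i(0,\infty)$, the operator $1+K(w,1)$ now has a kernel. So there is $0\ne f\in\cY$ with $f=-VRf$, for the undistorted operators. Lemma \ref{lem:inner}(b) applies with $\zeta=1$, and shows that $Rf\in\Lambda^{-1}\cH\subset\cX'$. Thus $f\in\cX$. So $1+VR(t_0+i\tau,\lambda)$ is not invertible on $\cX$ for an interval of $\tau>\kappa$. This contradicts Proposition \ref{prop:line}.
\end{proof}

\section{Applications to electrons in helical structures}\label{sec:applications}

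\subsection{Absolute continuity and band structure}\label{subsec:bands}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The negative spectrum of $H(t)$ is discrete. By analytic perturbation theory, it lies on countably many real analytic graphs over open intervals. None of them is constant, by Theorem \ref{thm:flat}. The same theorem shows that $0$ is not an eigenvalue for almost every $t$. In $(0,\infty)$, the singular part of the spectral measure of $H(t)$ is carried by the section of $\cT\cup\cE$ over $t$. The set $\cT$ consists of parabolas, and $\cE$ is described by Proposition \ref{prop:positive}. On each of these graphs the slope vanishes only on a null set. Removing these null sets gives (ii).

Let $\mathcal N\subset\R$ be a Borel set of measure zero. Since $\lambda_j'\ne0$ on $S_j$, each set $S_j\cap\lambda_j^{-1}(\mathcal N)$ has measure zero. By (ii), $1_{\mathcal N}(H(t))=0$ for almost every $t$. Hence $1_{\mathcal N}(H)=0$, which is (i).
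\end{proof}

In particular, the equation $H\psi=E\psi$ has no non-zero solution in $L^2(\R^3)$. The next statement is the band picture that was asked for in \cite{Ju}.

\begin{corollary}[Energy bands of a helical structure]\label{cor:bands}
The spectrum of $H$ is the union of $[0,\infty)$ and at most countably many closed intervals of positive length in $(-\infty,0]$. For every $\eps>0$, only finitely many of these intervals meet $(-\infty,-\eps]$.
\end{corollary}

\begin{proof}
The min-max values of $H(t)$ are continuous, non-positive, $2\pi$-periodic functions of $t$. They increase to $0$ with their index, uniformly by Dini's theorem. By Theorem \ref{thm:flat}, none of them is a negative constant. The spectrum of $H$ is the union of their ranges and $[0,\infty)$.
\end{proof}

\subsection{Ballistic motion along the axis}

We follow the approach of Asch and Knauf for crystals \cite{AK}. Embedded bands are included by means of Theorem \ref{thm:main}(ii).

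\begin{theorem}[Ballistic transport]\label{thm:ballistic}
Let $V$ be a helical potential, and let $0\ne f\in H^2(\R^3)$ with $xf\in L^2(\R^3)$. Then
$$\lim_{\tau\to\infty}\frac1\tau\,e^{i\tau H}xe^{-i\tau H}f$$
exists in $L^2(\R^3)$ and is not zero.
\end{theorem}

\begin{proof}
Heisenberg's equation gives
$$e^{i\tau H}xe^{-i\tau H}f=xf+\int_0^\tau e^{i\tau'H}\,2D_x\,e^{-i\tau'H}f\dd\tau' .$$
The Zak transform turns $2D_x$ into $H'(t)=2(D_x+t)$. By dominated convergence, it suffices to show the following for almost every $t$. For every $v\ne0$ in the domain of $H(t)$, the time averages of $e^{i\tau H(t)}H'(t)e^{-i\tau H(t)}v$ have a non-zero limit. We may assume that $t$ is regular and satisfies Theorem \ref{thm:main}(ii), so that $H(t)$ has no singular continuous spectrum.

By \eqref{HS}, the resolvents of $H(t)$ and $H_0(t)$ differ by a trace class operator. So the wave operator $W_+$ exists and is complete \cite[Theorem XI.9]{RS}. If $v=W_+v_0$, then $e^{-i\tau H(t)}v-e^{-i\tau H_0(t)}v_0$ tends to zero in $\cH$ and is bounded in $H^2$. Hence it tends to zero in $H^1$. Since $H'(t)$ commutes with $H_0(t)$, the limit is $W_+H'(t)v_0$. As $t$ is regular, $H'(t)$ is injective.

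If $v$ is an eigenvector and $P$ is the projection onto its eigenspace, the limit is $PH'(t)v$ by the mean ergodic theorem. Convergence for general $v$ follows by density in the graph norm. The limit map preserves the absolutely continuous subspace and each eigenspace. It remains to show that $PH'(t)v\ne0$ for all eigenvectors $v$, for almost every $t$.

Fix $j$. Let $S'$ be the set of $t\in S_j$ for which there is a unit eigenvector $v_t$ with eigenvalue $\lambda_j(t)$ and $\la H'(t)v_t,v_t\ra=0$. For $t,t'\in S'$,
$$(\lambda_j(t')-\lambda_j(t))\la v_{t'},v_t\ra=(t'-t)\la v_{t'},(2D_x+t+t')v_t\ra .$$
If $(t,v_t)$ were a limit of other pairs $(t',v_{t'})$ in $\R\times\cH$, this would give $\lambda_j'(t)=0$, which is false on $S_j$. So these pairs form a discrete subset of a separable space, and $S'$ is countable.
\end{proof}

\appendix

\section{Proofs}

\begin{proof}[Proof of Lemma \ref{lem:sobolev}]
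By H\"older's inequality, it suffices to show $\|u\|_{L^q(F)}\le C\|\Lambda u\|$ for $1/q=1/2-1/(2p)$. Sobolev's inequality in the plane gives $\|u(x,\cdot)\|_{L^q}\le C\|u(x,\cdot)\|_{H^\sigma}$.

Write $\beta_\nu=2\pi n'+r_m$, where $n'\in\Z$ and $r_m\in[0,2\pi)$ depends only on $m$. Different angular momenta are orthogonal in $H^\sigma$. So $\|u(x,\cdot)\|_{H^\sigma}=\|\tilde u(x)\|_{H^\sigma}$ for the periodic function $\tilde u(x):=\sum_\nu e^{2\pi in'x}u_\nu$. Its norm in $H^{1/2}(\R/\Z;H^\sigma)$ is at most $C\|\Lambda u\|$, and this space is embedded in $L^q(\R/\Z;H^\sigma)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:planar}]
(i) The kernel of $G(E)$ is $(2\pi)^{-1}K_0(kd)$, where $K_0$ is the Macdonald function, $d=|y-y'|$, and $k=\sqrt{-E}$ with $\Re k>0$. Consider
\begin{equation}\label{bessel}
K_0(kd)+\log k\sum_{j=0}^2\frac{(kd/2)^{2j}}{j!^2}.
\end{equation}
The added term is a trigonometric polynomial of degree two in the angle between $y$ and $y'$. So it acts as zero on $L^2_m$ for $|m|\ge3$. For $E$ away from $0$, it satisfies the bounds below by itself.

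We have $K_0(z)=-I_0(z)\log z+f(z^2)$ with $f$ entire. For $|kd|\le1$, the function \eqref{bessel} therefore contains $\log k$ only in terms of order at least $(kd)^6$. For $|z|\ge1$ and $\Re z\ge0$, the function $K_0$ and its derivatives with respect to $z^2$ are bounded, and for $|kd|\ge1$ we have $|k|^{-1}\le d$. In both ranges, for bounded $E$, the function \eqref{bessel} and its first two $E$-derivatives are bounded by $C\la d\ra^6(1+|\log d|)$.

After multiplication by $\la y\ra^{-8}\la y'\ra^{-8}$, these are Hilbert--Schmidt kernels with bounded norms. In particular the family is Lipschitz in $E$ on each half-plane, and hence precompact in the Hilbert--Schmidt class. So its restrictions to $L^2_m$ tend to zero uniformly.

(ii) Agmon's estimate \cite[Appendix A]{Ag} states that
$$\|\la y\ra^{-1}u\|_{H^j}\le C|E|^{(j-1)/2}\|\la y\ra(-\Delta_y-E)u\|_{L^2},\qquad j=0,1,$$
for $|E|\ge1$ and $u\in H^2(\R^2)$. By interpolation, the weighted resolvent has norm at most $C|E|^{\sigma-1/2}$ from $L^2$ to $H^{2\sigma}$. By duality the same holds from $H^{-2\sigma}$ to $L^2$, and a second interpolation gives the claim.
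\end{proof}

\end{document}
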